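\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\nc}{\newcommand}
\nc{\ggo}{\mathfrak{g}} \nc{\kg}{\mathfrak{k}} \nc{\pg}{\mathfrak{p}}
\nc{\ngo}{\mathfrak{n}} \nc{\ug}{\mathfrak{u}} \nc{\lgo}{\mathfrak{l}}
\nc{\zg}{\mathfrak{z}} \nc{\hg}{\mathfrak{h}} \nc{\gh}{\hat{\mathfrak{g}}}
\nc{\RR}{\mathbb{R}} \nc{\CC}{\mathbb{C}}
\nc{\xca}{\mathcal{X}} \nc{\aca}{\mathcal{A}} \nc{\fca}{\mathcal{F}}
\nc{\la}{\langle} \nc{\ra}{\rangle} \nc{\unm}{\tfrac12} \nc{\unc}{\tfrac14}
\nc{\ad}{\operatorname{ad}} \nc{\Ad}{\operatorname{Ad}} \nc{\tr}{\operatorname{tr}}
\nc{\Aut}{\operatorname{Aut}} \nc{\Der}{\operatorname{Der}} \nc{\Ric}{\operatorname{Ric}}
\nc{\Rm}{\operatorname{Rm}} \nc{\scal}{\operatorname{scal}} \nc{\nil}{\operatorname{nil}}
\nc{\mm}{\operatorname{M}} \nc{\rank}{\operatorname{rank}} \nc{\im}{\operatorname{im}}
\nc{\dv}{\operatorname{div}} \nc{\gr}{\operatorname{gr}}
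\nc{\Gl}{\mathrm{GL}} \nc{\Sl}{\mathrm{SL}} \nc{\Or}{\mathrm{O}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{On the birth of homogeneous Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the homogeneous Ricci flows that are not ancient, on every homogeneous space $G/K$. We prove that such a flow has a unique blow-up at its initial time. The blow-up is a nonflat expanding algebraic soliton, and the Lie brackets converge to it, modulo orthogonal changes of basis, at a power rate. In particular, algebraic collapse never occurs at a birth. The soliton is the graded algebra of a canonical filtration of the Lie algebra of $G$. Conversely, every filtration with a nonflat soliton metric on its graded algebra comes from exactly one flow.
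\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

On a homogeneous space the Ricci flow is an ODE, so it can be run in both time directions. Each end of a maximal solution is finite or infinite, and this gives four asymptotic problems. Lafuente and Lauret \cite{LfL14a} showed that whenever a normalized bracket flow converges, forward or backward, its limit is an algebraic soliton. They left open whether the flow can behave chaotically, and they gave examples in which the normalized brackets diverge although the geometry does not change.

The solitons are now well understood. They are algebraic \cite{J14}, and the expanding ones are isometric to solvsolitons by the solution of the Alekseevskii conjecture \cite{BL23,LfL14b}. There are also general theorems for three of the four ends. Finite extinction is treated in \cite{B15}, and ancient solutions in \cite{BLS19,KP26}. Immortal solutions subconverge to expanding solitons \cite{BL18}, and the recent preprint \cite{CCZ26} proves that the limit is unique.

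This paper is about the fourth end, a finite initial time, which we call the {\it birth} of the flow. Every homogeneous flow that has negative scalar curvature at some time has a birth. Cao and Saloff-Coste \cite{CS09} and Cao, Guckenheimer and Saloff-Coste \cite{CGS09} studied births in dimension three and found that a typical solution comes out of a sub-Riemannian geometry. Bell \cite{Be15} treated classes of four-dimensional examples. These works analyze the equations case by case. In general the curvature at a birth is $O(1/t)$ by \cite{BLS19}, so blow-up limits exist along subsequences. To our knowledge, it was not known whether they are solitons or whether they are unique.

We answer both questions and describe all the solutions. Consider an increasing Lie algebra filtration of $\ggo$, indexed by real weights $d\geq0$, with $\kg$ in weight zero. A {\it soliton datum} is such a filtration together with an expanding soliton metric on the graded algebra whose soliton derivation is the grading (Definition \ref{datum}). Our main result, Theorem \ref{main}, is the following.

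\begin{quote}
On any homogeneous space $G/K$, the invariant Ricci flows born at $t=0$ are in one-to-one correspondence with the nonflat soliton data. The metric behaves like $t^{1-d}$ in the directions of weight $d$, and the rescaled flow converges to the soliton at a power rate.
\end{quote}

If $G$ is not unimodular, the flow is taken here in the unimodular gauge of \cite{BL18}, which changes it only by equivariant diffeomorphisms. No genericity or diagonality of the metric is assumed.

It follows that the exponents $1-d$ are rational and take finitely many values in each dimension. On a compact homogeneous space, a flow is either ancient or born from a nilsoliton. The lowest step of the filtration gives the sub-Riemannian limits of \cite{CS09} in every dimension. These consequences are collected in Section \ref{conseq}.

The main difficulty is {\it algebraic collapse}: bounded curvature does not bound the Lie bracket. Collapse does occur as $t\to\infty$, and at a birth it cannot be excluded by a uniform estimate (see Section \ref{exC}). A second difficulty is that the monotone quantity of \cite{BL18} is built from the nilradical of $\ggo$, whereas the blow-up lives on a degeneration of $\ggo$ that depends on the solution. We compactify the problem by recording the limit of the Killing fields, even when it is no longer transitive (Section \ref{marked}). Near certain solitons of this compact system we construct the filtration and rule out collapse (Section \ref{near}). In Section \ref{proof} we show that, backward in time, every solution is eventually trapped near these solitons.

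\section{Preliminaries}\label{prel}

\subsection{Pairs}\label{pairs}
(See \cite{L12,L13} for background.) A {\it pair} $(\ggo,\kg,q)$ consists of a real Lie algebra $\ggo$ with bracket $\mu$, a subalgebra $\kg$, and an inner product $q$ on $\ggo/\kg$ for which $\kg$ acts faithfully by skew-symmetric maps. We put $n=\dim\ggo/\kg$. A pair defines a locally homogeneous space, and every invariant metric on a homogeneous space $G/K$ defines a pair. We always take $G$ connected and the action almost effective.

The Killing form $B$ is negative definite on $\kg$. We let $\pg$ be the $B$-orthogonal complement of $\kg$ and regard $q$ as an inner product on $\pg$. It is extended to $\ggo$ by $-B$ on $\kg$, with $\kg\perp\pg$. The nilradical $\nil(\ggo)$ lies in the kernel of $B$, hence in $\pg$, and $\ggo/\nil(\ggo)$ is reductive.

A sequence of pairs {\it converges} if the brackets converge when written in suitable orthonormal bases of $\kg$ and $\pg$. The limit is a pair, and the dimension of the nilradical cannot drop in the limit.

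Let $\mu_\pg$ be the $\pg$-component of $\mu|_{\pg\times\pg}$, and write $\pi(E)\mu=E\mu(\cdot,\cdot)-\mu(E\cdot,\cdot)-\mu(\cdot,E\cdot)$. The symmetric operator $\mm=\mm(\mu_\pg)$ is defined by $\la\mm,E\ra=\unc\la\pi(E)\mu_\pg,\mu_\pg\ra$. The Ricci operator is
$$
\Ric=\Ric^*-S(\ad H|_\pg),\qquad \Ric^*:=\mm-\unm B,
$$
where $S$ denotes the symmetric part and $q(H,X)=\tr\ad X$. We set $A:=I+2\Ric^*$, extended by zero on $\kg$. Thus
\begin{equation}\label{trA}
\tr A=n-\unm|\mu_\pg|^2-\tr_qB|_\pg.
\end{equation}

\subsection{The unimodular Ricci flow}
This is the equation $g'=-2g(\Ric^*\cdot,\cdot)$. Its solution through a given metric is equivariantly isometric, at each time, to the Ricci flow solution through that metric, and the two have the same interval of existence \cite{BL18}. They coincide if $\ggo$ is unimodular.

For $t>0$ we put $s=\log t$ and $q_s=t^{-1}g(t)$. By \eqref{trA}, the variation of $\tr A$ in the direction $q(E\cdot,\cdot)$ is $\la I-A,E\ra$. Hence
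\begin{equation}\label{flow}
q_s'=-q_s(A\cdot,\cdot),\qquad (\tr A)'=|A|^2-\tr A.
\end{equation}

\subsection{Weighted flags}\label{flags}
A {\it weighted flag} is a decreasing family of ideals $\ngo^d\subset\ggo$, $d>0$, which vanish for large $d$ and satisfy $[\ngo^a,\ngo^b]\subset\ngo^{a+b}$. Their union $\ngo$ is a nilpotent ideal. An inner product $q$ determines a symmetric operator $E=E(q)\geq 0$ with image $\ngo$, such that $\ngo^d$ is the sum of the eigenspaces with eigenvalue at least $d$. The eigenvalues, called the weights, do not depend on $q$. We always require the normalization
$$
\tr E=\tr E^2.
$$
Let $\ngo_d$ be the graded pieces of $\ngo$, with the inner products induced by $q$. Taking determinants in fixed bases, we define
$$
w_\ngo:=-\sum_{d>0}(1-d)\log\det q|_{\ngo_d},\qquad w:=w_\ngo-\log\det q|_{\pg/\ngo},\qquad L:=\tr A+w.
$$
The next lemma is a form of Lauret's estimate \cite{L10} and of the monotonicity formula of B\"ohm and Lafuente \cite{BL18}.

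\begin{lemma}\label{mono}
We have $\la A-E,E\ra\geq0$, with equality if and only if $E\in\Der(\ggo)$. Along \eqref{flow},
\begin{equation}\label{Lprime}
L'=|A-E|^2+\la A-E,E\ra.
\end{equation}
\end{lemma}

\begin{proof}
Since $B(\ngo,\cdot)=0$ and $\tr E=\tr E^2$, we have $\la A-E,E\ra=\unm\la\pi(E)\mu_\pg,\mu_\pg\ra$. By the definition of a flag, $\mu_\pg$ has components only in eigenspaces of $\pi(E)$ with nonnegative eigenvalue. This gives the inequality, with equality exactly when $\pi(E)\mu_\pg=0$. In that case $E\in\Der(\ggo)$, because $E$ commutes with $\ad\kg$ and $[\ngo,\ggo]\subset\pg$. Finally $w'=\la A,I-E\ra$, so $L'=|A|^2-\la A,E\ra$.
\end{proof}

The identity \eqref{Lprime} does not use that the subspaces $\ngo^d$ are compatible with the bracket.

\subsection{Real geometric invariant theory}
(See \cite{RS90,BL20}.) For a representation of a real reductive algebraic group, a vector is {\it semistable} if its orbit closure does not contain $0$. Equivalently, some invariant polynomial without constant term is nonzero on it, so semistability is an open condition. The zeros of the moment map are the vectors of least norm in their orbits. If such a vector lies in the closure of another orbit, then it has least norm in that closure.

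Given rational weights, let
$$
\mathsf H:=\Big\{(h_d)\in\prod_{d>0}\Gl(\ngo_d):\ \prod_{d>0}|\det h_d|^{1-d}=1\Big\},
$$
and let $v$ be the graded bracket induced on $\bigoplus\ngo_d$. If all the weights on $\ngo$ equal $1$, then $v=0$ and $w_\ngo=0$, and we agree to call $v$ semistable. Otherwise the word refers to $\mathsf H$. The stratification of the space of brackets gives the following result. In the notation of the references, $E|_\ngo=I+\beta/|\beta|^2$.

\begin{theorem}\label{canon}\cite{L10,BL20}
The nilradical $\ngo$ of $\ggo$ carries an $\Aut(\ngo)$-invariant weighted flag whose graded bracket is semistable. Its weights are rational and belong to a finite set depending only on $\dim\ngo$.
\end{theorem}

We call it the {\it canonical flag}. For any flag with rational weights, put $\phi(q):=w_\ngo(q)-\unm|v|_q^2$.

\begin{lemma}\label{git}
If $v$ is semistable, then $\phi$ is bounded above. Suppose that $v$, written in graded $q_j$-orthonormal bases, converges to $v_\infty$.
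\begin{itemize}
\item[(i)] If $v_\infty$ is semistable, then $w_\ngo(q_j)$ converges.
\item[(ii)] If $\mm(v_\infty)=-\unm(I-E)$, then $v_\infty$ is semistable and $\phi(q_j)\to\sup\phi$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $E|_\ngo\neq I$. Then $a:=2\tr_\ngo(I-E)=2\tr_\ngo(I-E)^2$ is positive. In graded $q$-orthonormal bases the bracket has the form $c\,(h\cdot v)$ with $c>0$ and $h\in\mathsf H$. Up to an additive constant,
$$
w_\ngo=a\log c,\qquad \phi\leq a\log c-\unm c^2r^2,\qquad r:=\inf|\mathsf H\cdot v|.
$$
This proves the first claim. In case (i), a homogeneous invariant polynomial that is nonzero at $v_\infty$ shows that $c_j\to c_\infty\in(0,\infty)$. In case (ii), $v_\infty$ is a zero of the moment map of $\mathsf H$, and taking the trace gives $|v_\infty|^2=a$. Hence $c_\infty r=|v_\infty|=\sqrt a$, and $\phi(q_j)$ tends to the maximum of the displayed upper bound.
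\end{proof}

For the canonical flag, $w$ is invariant under $\Aut(\ggo)$. Here we regard $w$ as a function of the inner product on $\ggo$, replacing $\pg/\ngo$ by $\ggo/\ngo$ at the cost of a constant. Indeed, an automorphism preserves $|v|$ and shifts $w_\ngo$ by a constant, which must vanish because $\phi$ is bounded above. It acts on $\ggo/\ngo$ with determinant $\pm1$, since derivations are traceless there and $\Aut(\ggo)$ has finitely many components.

\section{Homogeneous Ricci solitons and filtrations}\label{sol}

We call a pair a {\it soliton} if $D:=A$ is a derivation of $\ggo$. The solution of \eqref{flow} through it is then $q_s=q(e^{-sD/2}\cdot,e^{-sD/2}\cdot)$. We first show that solitons maximize $L$, and then we state the main theorem.

Let $\ngo=\nil(\ggo)$ and $\ug=\ggo/\ngo=\lgo\oplus\zg$, with $\lgo$ semisimple and $\zg$ the center. We identify $\kg$ with its image in $\ug$. The eigenvalues of $\ad Y$ depend only on the class of $Y$ in $\ug$. For $Y\in\pg/\ngo$ put
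$$
Q(Y):=B_\ug(Y,Y)+2\sum(\operatorname{Re}\zeta)^2,
$$
where $\zeta$ runs over the eigenvalues of $\ad Y|_\ngo$.

\begin{definition}
A pair is {\it of real type} if $\ggo$ has a subspace $W$ of dimension $n-\dim\ngo$ such that, for every nonzero $Y\in W$, the map $\ad Y$ has an eigenvalue outside $i\RR$.
\end{definition}

This condition is open among pairs whose nilradicals have a given dimension.

\begin{lemma}\label{real}
Suppose that $\kg\supset\kg_\lgo$ for some Cartan decomposition $\lgo=\kg_\lgo\oplus\pg_\lgo$. Then $\pg/\ngo=\pg_\lgo\oplus\zg_1$ with $\zg_1\subset\zg$, the function $Q$ is a quadratic form for which these two summands are orthogonal, and
\begin{equation}\label{Qineq}
\tr A\leq n-\tr_qQ-\unm|\mu_\ngo|^2,\qquad \mu_\ngo:=\mu|_{\ngo\times\ngo}.
\end{equation}
A pair is of real type if and only if it satisfies this hypothesis and $Q$ is positive definite.
\end{lemma}

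\begin{proof}
On each composition factor of the $\ggo$-module $\ngo$, the center $\zg$ acts by real or complex scalars, and there is a Euclidean or Hermitian product making $\kg_\lgo$ skew and $\pg_\lgo$ symmetric. Therefore $\kg_\lgo$, $\pg_\lgo$ and $\zg$ are mutually $B$-orthogonal, and every element of $\pg_\lgo\oplus\zg$ acts on the sum of the factors by a normal operator.

The projection of $\kg$ to $\lgo$ is always compactly embedded. So the hypothesis gives $\kg=\kg_\lgo\oplus(\kg\cap\zg)$, and the assertions about $\pg/\ngo$ and $Q$ follow. Let $Y_i$ be an orthonormal basis of $\pg\ominus\ngo$ and put $\theta_i=\ad Y_i|_\ngo$. By \eqref{trA},
$$
n-\tr A\geq\unm|\mu_\ngo|^2+\sum_i\big(2|S(\theta_i)|^2+B_\ug(Y_i,Y_i)\big).
$$
Schur's inequality $|S(\theta)|^2\geq\sum(\operatorname{Re}\zeta)^2$ now gives \eqref{Qineq}.

If $Q>0$, then $W=\pg\ominus\ngo$ shows that the pair is of real type. Conversely, let $\zg_0\subset\zg$ be the subspace of elements with imaginary spectrum. For every pair, $\kg\subset\kg_\lgo\oplus\zg_0$ for some Cartan decomposition. The preimage of $\kg_\lgo\oplus\zg_0$ in $\ggo$ meets $W$ trivially, so real type forces $\kg=\kg_\lgo\oplus\zg_0$. Then $\zg_1\cap\zg_0=0$ and $Q>0$.
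\end{proof}

We shall use the theorem that a homogeneous expanding Ricci soliton is isometric to a solvsoliton and diffeomorphic to a Euclidean space \cite[Corollary B]{BL23}. The computation in the third paragraph of the next proof follows \cite{LfL14b}.

\begin{proposition}\label{struc}
Let $(\ggo,\kg,q)$ be a soliton. Then $D$ is the operator $E$ of the canonical flag, and in particular $\im D=\ngo$. The pair is of real type, $Q=q$ on $\pg/\ngo$, and $\mm(\mu_\ngo)=-\unm(I-D)|_\ngo$. Moreover, the pair comes from a homogeneous space which is an expanding algebraic soliton.
\end{proposition}

\begin{proof}
For the canonical flag, $L$ is constant along the self-similar solution. So $D=E$ by Lemma \ref{mono}. We identify $\ug$ with $\ker D$ and put $\hg=\pg\cap\ug$.

Let $G=U\ltimes N$, where $N$ is simply connected and $U$ is the product of the vector group $\zg$ with the connected subgroup of $\Aut(\ggo)$ whose Lie algebra is $\lgo$. The connected subgroup $K\subset U$ with Lie algebra $\kg$ is closed. Otherwise the Lie algebra of its closure would contain a unit vector $X\in\hg$ with $\ad X$ skew-symmetric. This gives $\la\Ric^*X,X\ra\geq0$, whereas $\Ric^*=-\unm I$ on $\hg$. The maps $e^{sD}$ integrate to automorphisms of $G$ that fix $U$ pointwise. So $G/K$ is an expanding Ricci soliton, hence contractible, and every compact connected group of isometries of it has a fixed point. The subgroup with Lie algebra $\kg_\lgo$ is compact, because the semisimple factor of $U$ is linear. After a conjugation in $U=G/N$ we thus have $\kg_\lgo\subset\kg$, and Lemma \ref{real} applies.

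Let $\theta_i=\ad Y_i|_\ngo$ for an orthonormal basis $Y_i$ of $\hg$, and put $C=\sum[\theta_i,\theta_i^t]$. On $\ngo$ the soliton equation reads
$$
\mm(\mu_\ngo)+\unm C=-\unm(I-D).
$$
The $\theta_i$ commute with $D$, so $\la C,I-D\ra=0$. They are derivations, so $\la\mm(\mu_\ngo),C\ra=\unc\sum|\pi(\theta_i^t)\mu_\ngo|^2\geq0$. Hence $C=0$, which gives the formula for $\mm(\mu_\ngo)$.

The equation $C=0$ also says that the tuple $(\theta_i)$ has least norm in its conjugacy class. The closure of this class contains a tuple of normal operators, namely the action on the sum of the composition factors. So each $\theta_i$ is normal. Since $[\hg,\hg]\subset\kg$, we get $\la\Ric^*Y,Y\ra=-\unm Q(Y)$ for $Y\in\hg$, that is, $Q=q$.

Finally, $H$ is orthogonal to $\pg_\lgo\oplus\ngo$, so $H\in\zg_1$ and $\ad H$ is a normal derivation. Its symmetric part is therefore a derivation, and $\Ric=-\unm I+\unm D-S(\ad H)$ is of algebraic type.
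\end{proof}

\begin{proposition}\label{max}
\begin{itemize}
\item[(i)] If $(\ggo,\kg)$ is of real type, then the function $L$ of the canonical flag is bounded above.
\item[(ii)] Fix any weighted flag. Suppose that $(\ggo,\kg,q_j)$ converges to a soliton and that $|A(q_j)-E(q_j)|\to0$. Then $L(q_j)\to\sup L<\infty$.
\end{itemize}
\end{proposition}

\begin{proof}
For a pair of real type and a flag on its nilradical, \eqref{Qineq} and $|\mu_\ngo|\geq|v|$ give
\begin{equation}\label{Lmax}
L(q)\leq\text{const}+\big(\log{\det}_qQ-\tr_qQ\big)+\phi(q).
\end{equation}
The term in parentheses is largest when $q=Q$. Together with Lemma \ref{git}, this proves (i).

In (ii), the ideal $\ngo$ of the flag has the same dimension as the nilradical of the limit. So $\ngo=\nil(\ggo)$, and $(\ggo,\kg)$ is of real type by openness. By Proposition \ref{struc}, the operator of $Q$ with respect to $q_j$ tends to $I$, Lemma \ref{git}(ii) applies, and the two sides of \eqref{Lmax} differ by $o(1)$ along $q_j$.
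\end{proof}

Now let $G/K$ be a homogeneous space. A {\it filtration} is an increasing family of $\Ad(K)$-invariant subspaces $\ggo_{\leq d}$, $d\geq0$, which exhaust $\ggo$ and satisfy
$$
\kg\subset\ggo_{\leq0},\qquad[\ggo_{\leq a},\ggo_{\leq b}]\subset\ggo_{\leq a+b}.
$$
The graded Lie algebra $\gr\ggo$ contains $\kg$, and it has a derivation $D$ acting as $d$ in degree $d$.

\begin{definition}\label{datum}
A {\it soliton datum} is a filtration together with an $\Ad(K)$-invariant inner product $\bar q$ on $(\gr\ggo)/\kg$ such that $\Ric^*(\bar q)=-\unm(I-D)$. It is {\it nonflat} if $D\neq I$ on $(\gr\ggo)/\kg$.
\end{definition}

Choose an invariant splitting $\pg=\bigoplus\pg_d$ with $\ggo_{\leq d}=\kg\oplus\bigoplus_{c\leq d}\pg_c$. It identifies $\gr\ggo$ with $\ggo$ as a vector space. The two Killing forms agree on $\kg\times\ggo$, so $\pg$ is the complement of Section \ref{pairs} for both brackets.

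\begin{theorem}\label{main}
Let $g(t)$ be a $G$-invariant unimodular Ricci flow on $G/K$ whose maximal interval of existence has left endpoint $0$. Then there is a unique soliton datum such that, for some $\kappa>0$,
\begin{equation}\label{asym}
t^{-1}g(t)\big(t^{D/2}\cdot,t^{D/2}\cdot\big)=\bar q+O(t^\kappa),\qquad t\to0.
\end{equation}
This datum is nonflat. Conversely, every nonflat soliton datum arises from exactly one such flow.
\end{theorem}

Condition \eqref{asym} does not depend on the splitting, except for the value of $\kappa$.

\section{Blow-up limits and their Killing fields}\label{marked}

\subsection{Marked flows}
Fix constants $C_0,C_1,\dots$. A {\it marked flow} $x$ consists of a Ricci flow $g(t)$, $0<t<T$, $2\leq T\leq\infty$, defined near a point $o$ of an $n$-manifold and satisfying
\begin{equation}\label{bounds}
|\nabla^k\Rm|\leq C_kt^{-1-k/2},
\end{equation}
together with a Lie algebra $\Gamma$ of vector fields that are Killing for all $g(t)$. Isomorphic germs are identified. We call $x$ {\it transitive} if $\Gamma$ spans the tangent space at $o$. These are the Ricci flows of pairs satisfying \eqref{bounds}.

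Pulling back by the exponential map of $g(1)$ realizes all transitive marked flows on a ball of a fixed radius. This also works for locally homogeneous spaces, see \cite{BLS19,P19}. Let $\xca$ be their closure for smooth convergence of the metrics and of the spaces $\Gamma$, modulo $\Or(n)$. By \eqref{bounds}, $\xca$ is compact and metrizable, and $\dim\Gamma$ is locally constant on it.

For $x\in\xca$, let $\gh$ be the Lie algebra of germs of vector fields that are Killing for all $g(t)$ and normalize $\Gamma$. At each point,
$$
h(X,Y):=t^{-1}g(t)(X,Y)+\la\nabla X,\nabla Y\ra
$$
is an inner product on $\Gamma$. The bracket of $\Gamma$ is uniformly bounded with respect to $h$, since the second derivatives of a Killing field are given by the curvature. The $1$-form $\eta:=\unm\,d\log\det h$ depends continuously on $x$, and
$$
\eta(X)=\tr(\ad X|_\Gamma),\qquad X\in\gh.
$$

\begin{lemma}\label{hat}
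For every $x\in\xca$, the algebra $\gh$ is transitive, and $\tr(\ad X|_\Gamma)=\tr(\ad X|_{\gh})$ for all $X\in\gh$.
\end{lemma}

\begin{proof}
The map $X\mapsto(X,\nabla X)$, computed with $g(1)$, identifies $\Gamma$ with the fibres of a subbundle of $TM\oplus\mathfrak{so}(TM)$. Consider the orthogonal projection onto this subbundle, the tensors $g(t)$, the curvature of $g(1)$, and all their covariant derivatives. For any finite collection $Y$ of these tensors, the $\Or(n)$-orbit of $Y(p)$ is independent of $p$. Indeed, this holds for transitive flows and passes to limits. Singer's argument \cite{S60} applies unchanged in the presence of extra tensors. It shows that $\gh$ is transitive and that, for a large enough $Y$, the stabilizer of $Y(o)$ acts by local automorphisms of $x$.

Let $\hat\eta$ be the $1$-form defined like $\eta$, with $\gh$ in place of $\Gamma$. Every $\gh$-invariant vector field $V$ satisfies $\dv V=\hat\eta(V)$. To see this, take Killing fields $X,X_i\in\pg$ with $X=V$ and the $X_i$ orthonormal at $o$; then $\dv V=\sum\la[X,X_i],X_i\ra=\tr\ad X$.

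Now let $V$ be dual to $\eta-\hat\eta$. It is invariant under all local automorphisms, so $V=F(Y)$ for some smooth $\Or(n)$-equivariant map $F$. Take transitive flows $x_j\to x$. The field $F(Y_j)$ is $\Gamma_j$-invariant, so $\dv F(Y_j)=\eta_j(F(Y_j))$ by the same computation. In the limit $\hat\eta(V)=\eta(V)$, and hence $V=0$.
\end{proof}

So each $x\in\xca$ is the flow of a pair with Lie algebra $\gh$, marked with an ideal $\Gamma$. In particular it is real analytic and determined by its germ. The rescalings
$$
\sigma_sx:=\big(e^{-s}g(e^st),\Gamma\big),\qquad e^{-s}T\geq2,
$$
therefore act continuously on $\xca$.

By the lemma, the pair $\gh$ has $\Ric^*=\Ric+\nabla\eta$. Its unimodular flow is obtained by moving the base point along the vector field dual to $-\eta$. Let $h_s$ denote $h$ at time $e^s$ and at this moving point. Then the spectrum of $A$, the norm of $A'=dA/ds$, and the eigenvalues of $h_s$ relative to $h_0$ all depend continuously on $x$. So does
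$$
\chi(x):=-\tr A-\tfrac{d}{ds}\big|_0\log\det h_s.
$$

If $x$ is transitive, with isotropy $\kg\subset\Gamma$, we measure algebraic collapse by
$$
\Psi:=\det q|_{\Gamma/\kg}\,\big/\det h|_{\Gamma/\kg}\in(0,1].
$$
On $\kg$ the inner product $h_s$ is independent of $s$, and $h\leq-B\leq Ch$ there. Hence the projection onto $\kg$ along $\pg$ is $h$-bounded. It follows that
\begin{equation}\label{Psi}
(\log\Psi)'=\chi,\qquad C^{-1}q\leq h\leq C\Psi^{-1}q,\qquad|\mu|_q\leq C\Psi^{-1}.
\end{equation}

\subsection{Recurrent points}
We call $x\in\xca$ a {\it marked soliton} if $T=\infty$ and $\sigma_sx=x$ for all $s$.

\begin{lemma}\label{rec}
Suppose that $\sigma_{s_j}x\to x$ for some $s_j\to\infty$. Then $x$ is a marked soliton, the pair $\gh$ is a soliton, and its derivation $D$ preserves $\Gamma$. Moreover,
$$
h_s=h_0(e^{-sD/2}\cdot,e^{-sD/2}\cdot),\qquad\nil(\Gamma)=D\Gamma,\qquad\chi(x)=-\tr D|_{\gh/\Gamma}\leq0.
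$$
\end{lemma}

\begin{proof}
The algebras $\gh$ of $\sigma_{s_j}x$ subconverge to a subalgebra of the algebra $\gh$ of $x$. They have the same dimension, so the limit is all of it. Thus the pairs $(\gh,q_{s_j})$ converge to $(\gh,q_0)$. All these brackets lie in one orbit of $\Gl(\gh)$, and orbits are embedded submanifolds. Hence $q_{s_j}\to q_0$ modulo $\Aut(\gh)$, and $L(q_{s_j})\to L(q_0)$ for the canonical flag. By Lemma \ref{mono}, $L$ is constant for $s\geq0$ and $A=E$ is a derivation $D$.

Consequently $\sigma_sx$ is the original flow marked with $e^{-sD/2}\Gamma$. As $s\to\infty$ these subspaces converge to a $D$-invariant one. So $\sigma_sx$ converges to a fixed point, which must be $x$. The formulas for $h_s$ and $\chi$ follow. Finally, $\nil(\Gamma)$ is an ideal of $\gh$, so it equals $\Gamma\cap\nil(\gh)=\Gamma\cap\im D=D\Gamma$.
\end{proof}

By the Poincar\'e recurrence theorem, every $\sigma$-invariant probability measure is carried by the marked solitons. We call a marked soliton {\it full} if it satisfies the equivalent conditions
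$$
\chi=0,\qquad\im D\subset\Gamma,\qquad\dim\nil(\Gamma)=\rank A.
$$
The full solitons form a compact set $\fca\subset\xca$. The spectrum of $A$ takes finitely many values on $\fca$, by Proposition \ref{struc} and Theorem \ref{canon}. A full soliton need not be transitive.

\section{Convergence near a full soliton}\label{near}

\begin{proposition}\label{trap}
There is $\epsilon>0$ with the following property. Let $x\in\xca$ be transitive, and suppose that $\sigma_sx$ lies within distance $\epsilon$ of $\fca$ for all $s\leq s_0$. Then \eqref{asym} holds for a soliton datum, and $D$ has the same spectrum as $A$ at the nearby full solitons.
\end{proposition}

For a flow on $G/K$ the datum is $\Ad(K)$-invariant. For a general pair, invariance refers to $\kg$.

\begin{proof}
Write $\ggo=\Gamma$. We use $\delta$ for constants that tend to $0$ with $\epsilon$, and $\kappa$ for positive constants that may decrease from line to line.

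\medskip\noindent{\it Step 1: a splitting.}
For $s\leq s_0$ we have $|A'|\leq\delta$ and $|\chi|\leq\delta$, and the spectrum of $A$ is $\delta$-close to that of one diagonal matrix $E_0$ occurring on $\fca$. Choose $q_s$-orthonormal frames in which the spectral projections of the eigenvalue clusters of $A$ are constant. As $|A'|\leq\delta$, this can be done so that the coordinates $\xi$ of a fixed vector of $\pg$ satisfy
$$
\xi'=\big(-\unm E_0+O(\delta)\big)\xi.
$$
Extend this equation to $s>s_0$ with zero error term. The roughness of exponential dichotomies \cite{C78}, applied at each gap in the spectrum of $E_0$, gives a splitting $\pg=\bigoplus\pg_d$, indexed by the eigenvalues of $E_0$, which is $\delta$-close to the spectral splitting of $A$ for every $s\leq s_0$. Hence
$$
\tfrac{d}{ds}\log q_s(X,X)=-d+O(\delta),\qquad 0\neq X\in\pg_d.
$$
The splitting is determined by the extended equation, which is equivariant, so it is invariant under the isotropy. Let $D$ act as $d$ on $\pg_d$ and as zero on $\kg$.

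\medskip\noindent{\it Step 2: the filtration.}
By \eqref{Psi}, $\Psi^{-1}$ and $|\mu|_{q_s}$ are $O(e^{\delta|s|})$. A nonzero component of $\mu$ that takes the weights $a,b$ to the weight $c$ has $q_s$-norm
$$
\exp\big(\unm(a+b-c)s+O(\delta|s|)+O(1)\big).
$$
For small $\delta$ it follows that there are no components with $c>a+b$. So the spaces $\kg\oplus\bigoplus_{c\leq d}\pg_c$ form a filtration. Let $\lambda$ be the graded bracket, which is the sum of the components with $c=a+b$. Then
\begin{equation}\label{close}
|\mu-\lambda|_{q_s}+|\mu-\lambda|_{h_s}+|A-A_\lambda|_{q_s}=O(e^{\kappa s}),
\end{equation}
where $A_\lambda$ is the operator $A$ of $(\lambda,q_s)$. Here the factors $e^{\delta|s|}$ have been absorbed by taking $\delta$ small.

The spaces $\ngo^d=\bigoplus_{c\geq d}\pg_c$ form a weighted flag for $\lambda$. We define $E$, $w$ and $L=\tr A+w$ with this flag. By \eqref{Lprime} and \eqref{close},
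\begin{equation}\label{almost}
L'=|A-E|^2+\la A_\lambda-E,E\ra+O(e^{\kappa s}).
\end{equation}
The first two terms are nonnegative by Lemma \ref{mono}. So $L$ is bounded above on $(-\infty,s_0]$.

\medskip\noindent{\it Step 3: there is no collapse.}
We claim that
\begin{equation}\label{anchor}
w=-\log\Psi+O(1),\qquad s\to-\infty.
\end{equation}
It suffices to prove this along a sequence $s_j\to-\infty$ for which $\sigma_{s_j}x$ converges to some $x'$, marked with $\Gamma'$. By \eqref{close}, the bracket $\lambda$ converges to that of $\Gamma'$ in $h_{s_j}$-orthonormal bases. We may assume that our flag converges to a weighted flag on a nilpotent ideal $\ngo'\subset\Gamma'$. This ideal lies in the nilradical of the algebra $\gh$ of $x'$, so evaluation at the base point is injective on it. Therefore $q_{s_j}$ and $h_{s_j}$ are uniformly equivalent on $\ngo$, and the flag on $\ngo'$ evaluates to a flag that is $\delta$-close to the spectral flag of $A$.

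If $\epsilon$ is small, then $\ngo'=\nil(\Gamma')$ and the graded bracket of $\ngo'$ is semistable. Indeed, both conditions are open, so by compactness it is enough to check them for a limit of such objects as $\epsilon\to0$. In that limit $x'$ is a full soliton and $\dim\ngo'=\rank A$. So $\ngo'$ is the image of the soliton derivation, the flag is its spectral flag, and Proposition \ref{struc} and Lemma \ref{git}(ii) apply.

By Lemma \ref{git}(i), $w_\ngo(q_{s_j})$ is bounded. Since $\det h|_\kg$ is constant, we also have
$$
\log\Psi=\log\det q|_{\pg/\ngo}-\log\det h|_{\ggo/\ngo}+O(1).
$$
It remains to bound the last determinant from both sides.

The coefficients of the characteristic polynomial of $\ad_\lambda Y$, other than the leading one, are polynomials in $Y\in\ggo/\ngo$. Together they form a vector $P$. In $h_{s_j}$-orthonormal bases, $P$ converges to the corresponding vector $P'$ of $\Gamma'/\ngo'=\lgo\oplus\zg$. We may assume that this quotient is nonzero.

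The vector $P'$ is semistable for $\Sl(\Gamma'/\ngo')$. If not, there would be inner products of determinant one on whose unit balls the spectral radius $\rho(Y)$ of $\ad Y$ tends to zero. But $\rho$ is a norm on $\zg$, because $\ngo'=\nil(\Gamma')$. Also, a multiple of $\rho^2$ bounds the nondegenerate Killing form of the quotient $\lgo$. So the determinants on $\zg$ and on the quotient by $\zg$ would tend to infinity, a contradiction.

Thus some polynomial which transforms by a nonzero power of the determinant does not vanish at $P'$. Evaluating it along the sequence shows that $\det h_{s_j}|_{\ggo/\ngo}$ has a finite positive limit. This proves \eqref{anchor}.

Since $\Psi\leq1$, $\tr A$ is bounded and $L$ is bounded above, we conclude that $\Psi$ is bounded away from zero and that $L$ is bounded. By \eqref{Psi}, $|\mu|_{q_s}$ is bounded.

\medskip\noindent{\it Step 4: the rate.}
By \eqref{almost}, $L$ has a limit $L_{-\infty}$, and the two nonnegative terms in \eqref{almost} are integrable. Choose $s_j\to-\infty$ along which both tend to zero. By Lemma \ref{mono}, the pairs $(\lambda,q_{s_j})$ subconverge to a soliton. Proposition \ref{max}(ii), applied to $\lambda$, and \eqref{close} then give
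$$
L(s)\leq L_{-\infty}+O(e^{\kappa s}).
$$
Integrating \eqref{almost} yields $\int_{-\infty}^s|A-E|^2=O(e^{\kappa s})$. By the Cauchy--Schwarz inequality on unit intervals,
\begin{equation}\label{L1}
\int_{-\infty}^s|A-E|=O(e^{\kappa s}).
\end{equation}

\medskip\noindent{\it Step 5: the limit.}
Fix an inner product for which the $\pg_d$ are orthogonal, and write $q_s=\la b\cdot,b\cdot\ra$ with $b=b(s)$ preserving the flag. Then $bEb^{-1}=D$, and we can choose $b$ so that
\begin{equation}\label{b}
b'b^{-1}=-\unm(D+R),\qquad|R|\leq C|A-E|,
\end{equation}
where $R$ is block triangular with symmetric part $b(A-E)b^{-1}$. Write $b=(I+U)b_0$, with $b_0$ block diagonal and $U$ strictly raising weights. By \eqref{L1}, $e^{sD/2}b_0$ tends to an invertible limit with error $O(e^{\kappa s})$.

The map $U$ is bounded, because the $\pg_d$ are almost $q_s$-orthogonal. It satisfies
$$
U'=-\unm[D,U]+O(|R|).
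$$
The operator $[D,\cdot]$ has positive eigenvalues on weight-raising maps. Integrating from $-\infty$ therefore gives $U=O(e^{\kappa s})$.

Thus $b\,e^{sD/2}$ converges to a block diagonal map, and \eqref{asym} holds for some $\bar q$ making the $\pg_d$ orthogonal. Since $e^{sD/2}\in\Aut(\lambda)$, passing to the limit along the sequence of Step 4 gives $A_\lambda(\bar q)=D$.
\end{proof}

\section{The classification of non-ancient flows}\label{proof}

We now prove Theorem \ref{main}. By \cite{BLS19}, a homogeneous Ricci flow on $[a,b]$ satisfies
$$
|\Rm|(b)\leq C(n)\max\big\{(b-a)^{-1},\ \scal(b)-\scal(a)\big\}.
$$
For a flow on $(0,T)$, the scalar curvature is nondecreasing and at least $-n/(2t)$. Using the estimate on $[t/2,t]$ and then Shi's estimates, we obtain \eqref{bounds} for small $t$. After restricting and rescaling, our solution is thus a transitive point $x\in\xca$ with $\Gamma=\ggo$.

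Let $\aca$ be the set of limit points of $\sigma_sx$ as $s\to-\infty$. It is compact and invariant, and its elements have $T=\infty$.

\subsection{The limit set}

\begin{lemma}\label{exists}
$\aca$ contains a full soliton.
\end{lemma}

\begin{proof}
The time averages of the orbit over $[s,0]$ subconverge, as $s\to-\infty$, to an invariant probability measure on $\aca$. Since $(\log\Psi)'=\chi$ and $\Psi\leq1$, the integral of $\chi$ for this measure is nonnegative. The measure is carried by marked solitons, where $\chi\leq0$. So $\chi=0$ at one of them.
\end{proof}

\begin{lemma}\label{const}
The dimension of $\nil(\Gamma)$ is constant on $\aca$.
\end{lemma}

\begin{proof}
Let $m=\dim\ggo$, and let $N$ be the maximum of $\dim\nil(\Gamma)$ on $\aca$. We may assume that $N>0$. For an $h$-orthonormal basis $e_i$ of $\Gamma$, put
$$
Z_h(X):=\sum_{k=0}^{m^2}\ \sum_{i_1,\dots,i_k}\big(\tr(\ad X\ad e_{i_1}\cdots\ad e_{i_k})\big)^2.
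$$
The words in this sum span the unital associative algebra generated by $\ad\Gamma$. So the kernel of $Z_h$ is an ideal consisting of ad-nilpotent elements. It contains $\nil(\Gamma)$, which acts trivially on every composition factor, and hence it equals $\nil(\Gamma)$.

Let $\nu$ be the elementary symmetric function of degree $m-N+1$ of the eigenvalues of $Z_h$ relative to $h$. It is continuous and nonnegative, and $\aca_1:=\aca\cap\{\nu=0\}$ is the compact invariant set on which $\dim\nil(\Gamma)=N$.

Let $\Lambda_1\geq\dots\geq\Lambda_m$ be the eigenvalues of $h_s$ relative to $h_0$ for a marked flow $y$. Then $Z_{h_s}\geq\max\{1,\Lambda_1\}^{-m^2}Z_{h_0}$, and therefore
\begin{equation}\label{nu}
\nu(\sigma_sy)\geq\frac{\nu(y)}{\max\{1,\Lambda_1\}^{m^3}\,\Lambda_1\cdots\Lambda_{m-N+1}}.
\end{equation}
In particular $\nu(\sigma_sy)\geq e^{-Cs}\nu(y)$ for $s\geq0$.

At a marked soliton $z\in\aca_1$, the map $D|_\Gamma$ is diagonalizable, with nonnegative eigenvalues and rank $N$. By Lemma \ref{rec}, the denominator in \eqref{nu} tends to zero as $s\to\infty$. So there is $\tau_z\geq1$ such that $\nu(\sigma_{\tau_z}y)\geq2\nu(y)$ for all $y$ near $z$. Cover the marked solitons in $\aca_1$ by finitely many such neighbourhoods. Let $O$ be their union and $\tau$ the largest of the corresponding times.

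Every invariant measure on $\aca_1$ is carried by $O$. Hence, given $\gamma>0$ and any large $S$, each orbit segment of length $S$ starting close enough to $\aca_1$ spends time at most $\gamma S$ outside $O$. Along such a segment we use the doubling estimate whenever we are in $O$, and the general estimate otherwise. Then $\nu$ is multiplied by at least
$$
2^{(1-\gamma)S/\tau-1}e^{-C(\gamma S+\tau)}.
$$
Taking $\gamma$ small and $S$ large, we get $\nu(\sigma_Sy)\geq2\nu(y)$ on a neighbourhood $O_1$ of $\aca_1$.

Write $\nu(s)=\nu(\sigma_sx)$. There is $c>0$ such that, for very negative $s$, the inequality $\nu(s)\leq c$ implies $\sigma_sx\in O_1$. Since the orbit accumulates at $\aca_1$, we can choose such an $s$ with $\nu(s)\leq ce^{-CS}$. Then $\nu\leq e^{CS}\nu(s)\leq c$ on $[s-S,s]$, and so $\nu(s-S)\leq\unm\nu(s)$. By iteration, $\nu(s)\to0$ as $s\to-\infty$. Thus $\aca=\aca_1$.
\end{proof}

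We keep the notation $N$ for this constant dimension. Among the spectra of $A$ at the full solitons in $\aca$, choose one with least trace. Let $\fca_0$ be the compact set of full solitons in $\aca$ having that spectrum.

\begin{lemma}\label{isol}
$\fca_0$ has a closed neighbourhood $O_0$ with the following property. If $y\in\aca$ and $\sigma_sy\in O_0$ for all $s\leq0$, then $y\in\fca_0$.
\end{lemma}

\begin{proof}
For $y\in\xca$, let $\hat y$ be the transitive marked flow obtained by replacing $\Gamma$ with $\gh$. By Lemma \ref{hat}, $y$ and $\hat y$ have the same operator $A$.

We first check that $\hat y$ is close to $\fca$ when $y$ is close to $\fca_0$. Suppose that $y_j\to z\in\fca_0$ and $\hat y_j\to z'$. Then $z'$ is the flow of $z$, marked with an algebra $\Gamma'$ lying between the algebras $\Gamma$ and $\gh$ of $z$. Since $\Gamma'\supset\im D$, it is $D$-invariant, so $z'$ is a marked soliton. It has the same $A$ as $z$, and $\im D$ is a nilpotent ideal of $\Gamma'$. Hence $z'$ is full.

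So if $O_0$ is small and $y$ is as in the statement, Proposition \ref{trap} applies to $\hat y$. As $s\to-\infty$, the pairs $(\gh,q_s)$ converge to a soliton whose derivation $D$ has the chosen spectrum. Its nilradical has dimension $\rank D=N$. By Lemma \ref{const},
$$
N=\dim\nil(\Gamma)\leq\dim\nil(\gh)\leq N.
$$
Thus $\nil(\gh)\subset\Gamma$, and the pair $\gh$ is of real type by Proposition \ref{struc} and openness.

Let $E$ and $L$ refer to the canonical flag of $\gh$. By Proposition \ref{max}(i) and Lemma \ref{mono}, $\int_0^\infty|A-E|^2<\infty$. As $|A'|$ is bounded, the spectrum of $A$ tends to that of $E$ when $s\to+\infty$. The $\omega$-limit set of $y$ contains a recurrent point. This is a marked soliton in $\aca$ with $\rank A=\rank E=N$, so it is full by Lemma \ref{const}. Our choice of spectrum now gives
$$
|E|^2=\tr E\geq\tr D=|D|^2.
$$
On the other hand, Lemma \ref{mono} gives $|A-E|^2\leq|A|^2-|E|^2$, and $|A|\to|D|$ as $s\to-\infty$. Hence $|A-E|\to0$ as $s\to-\infty$.

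By Proposition \ref{max}(ii), the nondecreasing function $L$ tends to its supremum at $-\infty$. So it is constant, and $A=E$ is a derivation. Its image $\nil(\gh)$ lies in $\Gamma$. Therefore $y$ is a full soliton with the chosen spectrum.
\end{proof}

\subsection{From a flow to its datum}
Take $O_0$ within distance $\epsilon$ of $\fca$. We claim that $\sigma_sx\in O_0$ for all very negative $s$.

Suppose not. Choose $a_j\to-\infty$ with $\sigma_{a_j}x$ converging to a point of $\fca_0$, and let $b_j>a_j$ be the first time at which the orbit reaches $\partial O_0$. Then $b_j\to-\infty$. Also $b_j-a_j\to\infty$, because the points of $\fca_0$ are fixed. A limit of $\sigma_{b_j}x$ is then a point of $\aca\cap\partial O_0$ whose backward orbit stays in $O_0$. This contradicts Lemma \ref{isol}.

Proposition \ref{trap} now gives a soliton datum satisfying \eqref{asym}. It is unique, since \eqref{asym} shows that $\ggo_{\leq d}/\kg$ consists of the vectors $X$ with $g(t)(X,X)=O(t^{1-d})$, and then \eqref{asym} determines $\bar q$. If $D=I$ on $\pg$, then $g(t)\to\bar q$ and the solution extends past $t=0$. So the datum is nonflat.

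\subsection{From a datum to its flow}
Fix a nonflat soliton datum and a splitting, and let $\lambda$ be the graded bracket. We have
\begin{equation}\label{degen}
e^{-sD/2}\cdot\mu=\lambda+O(e^{\kappa s}),\qquad s\to-\infty.
\end{equation}
In the variable $p_s=q_s(e^{sD/2}\cdot,e^{sD/2}\cdot)$, equation \eqref{flow} therefore reads
$$
p'=F(p)+F_1(s,p).
$$
Here $p'=F(p)$ is the corresponding equation for $\lambda$, we have $F(\bar q)=0$, and $F_1=O(e^{\kappa s})$ in $C^1$ near $\bar q$.

The linearization $J$ of $F$ at $\bar q$ has no eigenvalue with positive real part. Otherwise the unstable manifold theorem would give a nonconstant solution of $p'=F(p)$ tending to $\bar q$ as $s\to-\infty$. By Proposition \ref{max}(ii) and Lemma \ref{mono}, $L$ would be constant along the corresponding flow on $\lambda$, so $A=E$. Step 5 of Proposition \ref{trap}, with $R=0$, would then give $p\equiv\bar q$.

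Hence $\|e^{\tau J}\|\leq C_\gamma e^{\gamma\tau}$ for all $\tau\geq0$ and $\gamma>0$. Let $0<\kappa'\leq\kappa$. The solutions with $\xi:=p-\bar q=O(e^{\kappa's})$ are exactly the solutions of
$$
\xi(s)=\int_{-\infty}^se^{(s-r)J}\big(F(\bar q+\xi)-J\xi+F_1(r,\bar q+\xi)\big)\,dr.
$$
On any sufficiently large ball for the norm $\sup_{s\leq s_0}e^{-\kappa's}|\xi(s)|$, the right side is a contraction once $s_0$ is negative enough. So exactly one flow satisfies \eqref{asym}. It does not extend to $t=0$, because $D\neq I$. This completes the proof of Theorem \ref{main}. \qed

\section{Consequences and examples}\label{conseq}

\begin{corollary}\label{cor}
Let $g(t)$ be a Ricci flow on $G/K$ born at $t=0$.
\begin{itemize}
\item[(i)] Take the reductive decomposition with $B(\kg,\pg)=0$. The bracket flow, normalized to represent $t^{-1}g(t)$, converges modulo $\Or(n)$ to a nonflat expanding algebraic soliton as $t\to0$. If $G$ is unimodular, then the bracket flow itself converges.
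\item[(ii)] As $\tau\to0$, the flows $\tau^{-1}g(\tau t)$ converge smoothly, in local coordinates at the origin, to the flow of one solvsoliton.
\item[(iii)] The weights are rational and belong to a finite set depending only on $n$. If $G$ is unimodular, then $-2t\scal(g(t))$ tends to the positive rational number $n-\tr D$.
\item[(iv)] If $G$ is compact, then the limit is a nilsoliton.
\end{itemize}
\end{corollary}

\begin{proof}
Convergence modulo $\Or(n)$ follows from \eqref{asym} and \eqref{degen}, and Proposition \ref{struc} describes the limit. A flat limit would be unimodular with $\Ric^*=0$, which is excluded by $D\neq I$.

In the unimodular case, the frame of the bracket flow differs from $b(s)$ in \eqref{b} by an orthogonal map whose speed is $O(|R|)$. This map converges by \eqref{L1}, which proves (i). Convergence of brackets implies smooth convergence in canonical coordinates \cite{L12}, and (ii) follows.

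Part (iii) follows from Proposition \ref{struc} and Theorem \ref{canon}, since $n-\tr D=|I-D|^2$. In (iv), every $\ad Y$ in the limit algebra has imaginary spectrum. As the limit is of real type, its nilradical has dimension $n$.
\end{proof}

\begin{corollary}
Let $g(t)$ be as in Theorem \ref{main}, and let $d_1$ be the least weight on $\pg$. The cometrics of $t^{d_1-1}g(t)$ converge, as $t\to0$, to the cometric defined by $\bar q$ on the invariant distribution $\ggo_{\leq d_1}/\kg$. If this distribution is bracket generating, then the distances converge to its Carnot--Carath\'eodory distance.
\end{corollary}

\begin{proof}
By \eqref{asym}, the metric $t^{d_1-1}g(t)$ is $(1+o(1))$-bi-Lipschitz to $\bigoplus_d t^{d_1-d}\bar q|_{\pg_d}$. The latter is the usual monotone Riemannian approximation of the sub-Riemannian metric.
\end{proof}

\subsection{Example: the group $\Sl_2(\RR)$}
The graded algebra is unimodular and three-dimensional, so the soliton is $Nil$ or $Sol$.

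For $Nil$ the weights are $\tfrac23,\tfrac23,\tfrac43$. The filtration is given by any plane that is not a subalgebra, and $\bar q$ is any graded inner product with the right scalar curvature. These data depend on five parameters.

For $Sol$ the weights are $0,1,1$. The filtration is given by a line $\RR X$ with $X$ hyperbolic. The inner product must make $\ad X$ symmetric on $\ggo/\RR X$, and the length of $X$ is prescribed. These data depend on four parameters.

Adding the time variable, we obtain a six-parameter and a five-parameter family of left-invariant metrics. This agrees with the generic and the exceptional behavior found in \cite{CGS09}.

\subsection{Example: no uniform bound for the bracket}\label{exC}
Let $K$ be trivial, and let $X\in\ggo$ be such that $\ad X$ is semisimple with an eigenvalue outside $i\RR$. Put $\ggo_{\leq0}=\RR X$ and $\ggo_{\leq1}=\ggo$. The graded algebra is $\RR X\ltimes_\theta\RR^{n-1}$, where $\theta$ is induced by $\ad X$. Choose $\bar q$ so that $\theta$ is normal and $\bar q(X,X)=2|S(\theta)|^2$. This is a soliton datum, so exactly one flow is born from it.

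For $\ggo=\mathfrak{sl}_2(\CC)$ and $X=(a+i)\operatorname{diag}(1,-1)$, $a>0$, the norm of the limit bracket tends to infinity as $a\to0$, while its curvature stays bounded. Thus the normalized bracket is bounded near the birth of each solution, but no bound holds for all solutions on a given space.

\end{document}
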